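# Lindemann–Weierstrass measures with an exponent independent of the degree of the field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\alpha_1,\dots,\alpha_t$ be $\mathbb Q$-linearly independent algebraic numbers generating a field of degree $d$. For integer polynomials $P$ of degree at most $D$ and height at most $H$, the known bounds $|P(e^{\alpha_1},\dots,e^{\alpha_t})|\gg H^{-\omega}$ have $\omega$ of order at least $d^{t+1}D^t$. We show that $\omega=\frac92\binom{D+t}{t}$ is admissible for every $d$. This is optimal up to an absolute factor. We also prove a completely explicit bound with $\omega=d\binom{D+t}{t}-1+\varepsilon$.

## 1. Introduction

Let $\alpha_1,\dots,\alpha_t$ and $d$ be as above. Let $c\ge1$ bound the absolute values of the conjugates of the $\alpha_i$, and let $q$ be a positive integer such that all $q\alpha_i$ are algebraic integers. Let $P\in\mathbb Z[X_1,\dots,X_t]$ be nonzero, of degree at most $D\ge 1$, with coefficients at most $H$ in absolute value. Put $N=\binom{D+t}{t}$.

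Let $\omega$ be the infimum of the exponents $w$ such that $|P(e^{\alpha_1},\dots,e^{\alpha_t})|\ge CH^{-w}$ for all such $P$ and $H$, with some $C=C(\alpha,D,w)>0$. The box principle gives $\omega\ge N-1$ if the $\alpha_i$ are real, and $\omega\ge N/2-1$ in general.

### Previous results

The bound $\omega\le N-1$ is classical when the field is $\mathbb Q$ or imaginary quadratic [Sh]. For general fields the following is known.

* Roy [R], improving on Ably [A], proved
$$|P(e^{\alpha_1},\dots,e^{\alpha_t})|\ge H^{-3dS^t}\exp\big(-(cqS)^{18S^t}\big),\qquad S=6dt\,(t!)D .$$
Sert's sharper explicit bound [Se] corresponds to $S$ of order $dtD$.
* The Siegel–Shidlovskii method gives $\omega\le c(t)\,d^{t+1}D^t$, by work of Lang, Galochkin and Shidlovskii. See [Sh], and [AF] for a recent account of the method.
* For $t=1$, the best general exponent is due to Fischler and Rivoal [FR1], improving on Mahler and Zheng. It is at least $(2d^2+2d\sqrt{d^2-d}-d)D-1$.
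* For $t=D=1$, this is Kappe's 1966 bound $4d^2-2d$ for the irrationality exponent of $e^\alpha$. For certain quadratic $\alpha$, such as $\sqrt2$, it was lowered to $4$ in [FR2].

### New results

Write $|b|=\max_j|b_j|$. Let $\mathbb L\subset\mathbb C$ be the field generated over $\overline{\mathbb Q}$ by all $e^\beta$ with $\beta\in\overline{\mathbb Q}$.

**Theorem 1.** *Let $N\ge2$, let $\xi_1,\dots,\xi_N\in\mathbb L$, and let $\mu>\frac92(N-1)$. Then only finitely many $b\in\mathbb Z^N$ satisfy*
$$0<|b_1\xi_1+\dots+b_N\xi_N|\le|b|^{1-\mu}.\tag{1}$$

**Theorem 2.** *Let $N\ge2$, and let $\beta_1=0,\beta_2,\dots,\beta_N$ be distinct elements of a number field $K\subset\mathbb C$ of degree $d$. Let $c\ge1$ bound the absolute values of their conjugates, and let $q$ be a positive integer such that all $q\beta_j$ are algebraic integers. For $0<\varepsilon\le1$ put $\Omega=(12d^2N^2/\varepsilon)^{3dN^2}$. Then every nonzero $b\in\mathbb Z^N$ with $|b|\le H$ satisfies*
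$$\Big|\sum_jb_je^{\beta_j}\Big|\ge H^{1-dN-\varepsilon}\exp\big(-(2cq)^\Omega\big).$$
*If $K\not\subset\mathbb R$, then $dN$ may be replaced by $dN/2$ in the exponent of $H$.*

Apply both theorems to the $N$ monomials of degree at most $D$ in the $e^{\alpha_i}$. This gives the following.

**Corollary.** *In the setting of Roy's theorem, with $N=\binom{D+t}t$,*
$$|P(e^{\alpha_1},\dots,e^{\alpha_t})|\ge H^{1-dN-\varepsilon}\exp\big(-(2cqD)^\Omega\big),$$
*and*
$$\omega\le\min\Big\{dN,\ \tfrac92(N-1)\Big\}-1 .$$

For $t=1$, the exponent of about $4d^2D$ thus becomes $\frac92D-1$, or $d(D+1)-1$ with an explicit constant. Theorem 1 has two further immediate consequences.

* Every real irrational number in $\mathbb L$ has irrationality exponent at most $9/2$. Examples are $e^\alpha$, $\sin\alpha$ and $\tan\alpha$ for real algebraic $\alpha\neq0$.
* For polynomials whose coefficients are integers of a number field $k$, with all conjugates bounded by $H$, every exponent larger than $\frac92([k:\mathbb Q]N-1)-1$ is admissible. To see this, expand the coefficients in an integral basis.

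We do not reach the exponent $N-1$ in general, and Theorem 1 is ineffective. The constant in Theorem 2 deteriorates faster with $D$ than the constants of Roy and Sert, so Theorem 2 improves their bounds only for large $H$.

### Method and credit

Both proofs regard the coefficient vector $b$ as a point close to a hyperplane. They filter polynomials by their order of vanishing along a hypersurface, as in [FW] and [CZ]. Auxiliary torus variables $Y$ allow a single derivation to preserve all conjugates of the hyperplane. They play the role of the grading in Chudnovsky's graded Padé approximations [C1, FR2].

Theorem 1 uses Roth's method with moving targets, in the spirit of [V]. Each solution receives its own variable $w$, rescaled by a product of Dwork's constants $p^{1/(p-1)}$; compare [BR]. The truncated exponential then has small height, while the point of evaluation has large height. Roth-type arguments have recently been applied to $\pi$ and to logarithms [O, C2], and the use of truncated series is inspired by that work. Theorem 2 uses one of Laurent's interpolation determinants.

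Sections 2 and 3 are independent, and each has its own notation.

## 2. Proof of Theorem 1

### 2.1. Tools and reductions

Let $h$ be the absolute logarithmic Weil height. The height of a polynomial is the projective height of its coefficient vector. If $F$ has algebraic integer coefficients, let $\|F\|$ be the maximum, over all complex embeddings, of the sum of the absolute values of its coefficients. Then $\|FF'\|\le\|F\|\,\|F'\|$ and $h(F)\le\log\|F\|$.

**Siegel's lemma.** *For each number field $k$ there is $c_k\ge1$ with the following property. A homogeneous linear system of rank $\varrho<\nu$ in $\nu$ unknowns, with coefficients in $\mathcal O_k$ of size $\|\cdot\|\le A$ (where $A\ge1$), has a nonzero solution in $\mathcal O_k^\nu$ with entries of size at most $c_k(c_k\nu A)^{\varrho/(\nu-\varrho)}$.*

**Product theorem** (Faltings [F]; see Evertse [E]). *Given $k\ge2$, $n_1,\dots,n_k\ge1$ and $\theta>0$, there is $C$ with the following property. Let $F\ne0$ be a polynomial over $\overline{\mathbb Q}$ in $k$ blocks of $n_1,\dots,n_k$ variables, of degree at most $d_i$ in block $i$, where $d_i/d_{i+1}\ge C$. Give weight $1/d_i$ to the variables of block $i$. Suppose that the Taylor expansion of $F$ at an algebraic point $(p_1,\dots,p_k)$ has no monomial of weight less than $\theta$. Then for some $i$ there is a nonzero polynomial $A$ over $\overline{\mathbb Q}$ with*
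$$A(p_i)=0,\qquad\deg A\le C,\qquad d_i\,h(A)\le C\,(h(F)+d_1).$$

The cited theorem gives a proper subvariety through $p_i$ whose degree and height satisfy such bounds. One obtains $A$ from its Chow form.

Multiply the $\xi_j$ by a common factor and decrease $\mu$ slightly. We may then assume that $\xi_j=\sum_\beta a_{j\beta}e^\beta$ is a finite sum with algebraic integers $a_{j\beta}$.

Suppose that (1) has infinitely many solutions. Dividing a solution by the gcd of its coordinates gives a solution, and each vector has only finitely many multiples that are solutions. So there is a sequence of primitive solutions $b$ with $H:=|b|\to\infty$.

Let $K\subset\mathbb C$ be a Galois number field containing all the $a_{j\beta}$ and $\beta$. Let $\gamma_1,\dots,\gamma_\rho$ be a basis of the additive group generated by $1$ and the conjugates of the $\beta$. Let $q$ be a common denominator of the $\gamma_l$.

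For $\sigma\in\operatorname{Gal}(K/\mathbb Q)$, the $\sigma\gamma_l$ form another basis of this group. Hence there is $\ell_\sigma\in\mathcal O_K[X_1,\dots,X_N,Y_1,\dots,Y_\rho]$, linear and homogeneous in $X$, such that
$$\ell_\sigma^{\,\sigma}(X,e^{\sigma\gamma_1},\dots,e^{\sigma\gamma_\rho})=c_\sigma\sum_j\xi_jX_j,\qquad c_\sigma\ne0.\tag{2}$$
The superscript means that $\sigma$ is applied to the coefficients. Let $\delta$ bound the degrees of all $\ell_\sigma$ in each $Y_l$.

Put $\tau=\dfrac2{9(N-1)}$, so that $1/\mu<\tau$. Fix $\epsilon>0$ and integers $M>\delta$ and $m$ with
$$1/\mu+4\epsilon<\tau,\qquad3\rho\delta/M\le\epsilon,\qquad m\epsilon^2\ge2[K:\mathbb Q].\tag{3}$$

### 2.2. A variety on which $b$ is generic

Call a polynomial depending on $b$ *small* if it has integer coefficients, bounded degree, and $\|\cdot\|\le H^{o(1)}$.

**Lemma 3.** *After passing to a subsequence, there is $n\ge1$ and, for each $b$, a point $\bar x\in\mathbb Q^n$ and small polynomials $f,g_1,\dots,g_N\in\mathbb Z[x_1,\dots,x_n,y]$ with the following properties.*

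(a) *$f$ is monic in $y$ and absolutely irreducible.*

(b) *There are a positive integer $\Delta$, a number $\chi\in\mathbb Q^\times$ and a series $\varphi\in\mathbb Q[[z_1,\dots,z_n]]$ such that $f(\bar x+\Delta z,\varphi(z))=0$ and*
$$X(z):=\chi\,g(\bar x+\Delta z,\varphi(z))\in\mathbb Z[[z]]^N,\qquad X(0)=b.$$
*Moreover $X(z)$ converges and satisfies $|X(z)-b|\le H^{1-\mu}$ for $|z|\le H^{-C_0}$, with $C_0$ independent of $b$.*

(c) *For each $k$ there is $\eta_k>0$ such that, for $H$ large, every nonzero $A\in\overline{\mathbb Q}[x]$ of degree at most $k$ with $A(\bar x)=0$ has $h(A)\ge\eta_k\log H$.*

*Proof.* We may assume $b_1\ne0$ throughout the sequence. Fix a nonprincipal ultrafilter on the sequence. In the corresponding ultrapower of $\mathbb Q$, let $\mathbb F$ be the subfield of elements $a$ with $h(a)/\log H\to0$ along the ultrafilter. It is the fraction field of its subring $\mathbb I$ of integer sequences.

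A root of a polynomial $A$ in one variable has height at most $h(A)+\log2$. So $\mathbb F$ is algebraically closed in the ultrapower. Since $b$ is primitive, the field $\mathbb F'=\mathbb F(b_2/b_1,\dots,b_N/b_1)$ differs from $\mathbb F$. It therefore has transcendence degree $n\ge1$ over $\mathbb F$. All its elements have height $O(\log H)$.

Write $\mathbb F'=\mathbb F(\bar x,\bar y)$, where $\bar x$ is a transcendence basis. After multiplying $\bar y$ by a suitable element of $\mathbb I[\bar x]$, its monic minimal polynomial over $\mathbb F(\bar x)$ is given by some $f\in\mathbb I[x,y]$. We have $f_y(\bar x,\bar y)\neq0$. Also $b=\chi\, g(\bar x,\bar y)$ for some $g_j\in\mathbb I[x,y]$ and some $\chi$ of height $O(\log H)$.

Let $h_k$ be the least height of a nonzero rational polynomial of degree at most $k$ vanishing at $\bar x$. Since $\bar x$ is algebraically independent over $\mathbb F$, the limit of $h_k/\log H$ along the ultrafilter is positive.

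These statements amount to countably many conditions, each holding on a set of the ultrafilter. A diagonal choice gives a subsequence along which they hold in the ordinary sense. This proves (c) for rational $A$.

For general $A$, the span of the conjugates of $A$ is defined over $\mathbb Q$, and its elements vanish at $\bar x$. Its Plücker coordinates have height $O_k(h(A)+1)$. By Cramer's rule it contains a nonzero rational polynomial of height $O_k(h(A)+1)$. This proves (c).

Replace $f$ by its monic $\mathbb Q$-irreducible factor vanishing at $(\bar x,\bar y)$. This factor is small by Gauss's lemma and Gelfond's inequality. It is absolutely irreducible because it has a smooth rational zero. This proves (a).

For (b) we use Eisenstein's argument. Clear the denominators of $f(\bar x+z,\bar y+s)$ to obtain $F\in\mathbb Z[z,s]$ with $\|F\|\le H^{O(1)}$. Put $a=F_s(0,0)\neq0$. Then
$$a^{-2}F(a^2z,as)=s-R(z,s),$$
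where $R$ lies in the ideal $(z_1,\dots,z_n,s^2)$ of $\mathbb Z[z,s]$. Iterating $s\mapsto R(z,s)$ gives a root $s(z)\in\mathbb Z[[z]]$ with $s(0)=0$. For a suitable $\eta=H^{-O(1)}$, this map is a contraction of the disc $|s|\le\eta$ whenever $|z|\le\eta^2$. So $s(z)$ converges there and is bounded by $\eta$.

The series $\chi g(\bar x+a^2z,\bar y+as(z))-b$ has no constant term, and its coefficients have a common denominator at most $H^{O(1)}$. Multiplying $z$ by this denominator makes the series integral. It is bounded by $H^{O(1)}$ on a polydisc of radius $H^{-O(1)}$. Schwarz's lemma gives the required bound on a smaller polydisc. ∎

### 2.3. The space attached to one solution

Let $E$ be the largest integer with $E^E\le H^\mu$. Then $E\log E\sim\mu\log H$. Put
$$\varpi=q\prod_{p\le E}p^{1/(p-1)},\qquad\mathsf e_l(w)=\sum_{a=0}^E\frac{(\gamma_l\varpi w)^a}{a!}\quad(1\le l\le\rho),$$
where $p$ runs over primes.

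The number $\varpi$ is an algebraic integer whose conjugates all have absolute value $\varpi$. By Mertens' estimate, $\varpi\asymp E$. Since $v_p(a!)\le a/(p-1)$, the polynomial $\mathsf e_l$ has algebraic integer coefficients, and $\|\mathsf e_l\|\le e^{O(E)}$.

We work in $\mathcal O[w,Y]$, where $\mathcal O$ is the domain $\overline{\mathbb Q}[x,y]/(f)$. Put
$$\lambda_\sigma=\ell_\sigma\big(g,\ Y_1\mathsf e_1(w),\dots,Y_\rho\mathsf e_\rho(w)\big).$$
Let $r$ be a positive integer. Below, $I$ is a multi-index with $0\le I_l<Mr$, and $g^J$ is a product of $|J|$ of the $g_j$.

* A *plain term* is an element $w^aY^Ig^J$ with $|J|=r$ and $0\le a\le\tau Er$. Let $\mathcal V$ be the span of the plain terms.
* A *$\sigma$-term* is an expression $w^a\lambda_\sigma^kY^Ig^J$ with $k+|J|=r$ and $0\le a\le(\rho M+1)Er$. Its *weight* is $\frac a{Er}+\frac kr$.

**Lemma 4.** *Fix $b$ and $\sigma$, and let $r$ be large enough. Then $\mathcal V$ has a basis $(P_j)$, with numbers $\nu_j\in[0,1]$ of mean at least $2\tau-2\epsilon$, such that $P_j$ is a linear combination of $\sigma$-terms of weight at least $\nu_j$.*

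*Proof.* Let $S_r\subset\mathcal O$ be the span of the $g^J$ with $|J|=r$. For large $r$, $\dim S_r$ is a nonzero polynomial in $r$ of degree at most $N-1$.

Let $V$ be the space of polynomials in $Y$ with coefficients in $S_r$ and partial degrees less than $Mr$. Let $F^k\subset V$ consist of the products of $\ell_\sigma(g,Y)^k$ with polynomials having coefficients in $S_{r-k}$ and partial degrees less than $Mr-\delta k$. These spaces decrease as $k$ increases.

By (1) and (2), $\ell_\sigma(b,Y)\ne0$. So $\ell_\sigma(g,Y)$ is nonzero in the domain $\mathcal O[Y]$. Hence, uniformly for $k\le3\tau r+1$ as $r\to\infty$,
$$\frac{\dim F^k}{\dim V}\ge\Big(1-\frac kr\Big)^{N-1}\Big(1-\frac\delta M\Big)^\rho-o(1)\ge1-(N-1)\frac kr-\frac{\rho\delta}M-o(1).$$

For $P\in\mathcal V$, expand $P(w,Y/\mathsf e(w))=\sum_{a\ge0}P_{[a]}(Y)w^a$ with $P_{[a]}\in V$. For $0\le s\le3\tau$, define $\mathcal V(s)\subset\mathcal V$ by the conditions
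$$P_{[a]}\in F^{\lceil sr-a/E\rceil}\qquad(0\le a<sEr).$$

Let $P\in\mathcal V(s)$. For $a<sEr$, the element $w^aP_{[a]}(Y\mathsf e(w))$ is a combination of $\sigma$-terms of weight at least $s$. The difference between $P$ and the sum of these elements lies in $V[w]$. It has order at least $sEr$ and degree at most $(\rho M+1)Er$ in $w$. So $P$ is a combination of $\sigma$-terms of weight at least $s$.

Since $\dim\mathcal V\ge\tau Er\dim V$, counting conditions gives
$$\frac{\operatorname{codim}\mathcal V(s)}{\dim\mathcal V}\le\frac{(N-1)s^2}{2\tau}+\frac{s\rho\delta}{\tau M}+o(1)\le\Big(\frac s{3\tau}\Big)^2+2\epsilon .$$
Take a basis adapted to the decreasing filtration $\mathcal V(s)$, and let $\nu_j$ be the largest $s\le 3\tau$ with $P_j\in\mathcal V(s)$. The mean of the $\nu_j$ is
$$\int_0^{3\tau}\frac{\dim\mathcal V(s)}{\dim\mathcal V}\,ds\ge3\tau-\tau-2\epsilon.\qquad∎$$

### 2.4. The auxiliary polynomial

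Choose $m$ solutions from our sequence, and mark the associated objects with an index $i=1,\dots,m$. Then choose a real number $U$, and put
$$r_i=\lfloor U/(E_i\log E_i)\rfloor,\qquad K'=K(\varpi_1,\dots,\varpi_m).$$
We make an infinite sequence of such choices, in which
$$E_1\to\infty,\qquad\frac{\log E_{i+1}}{E_i\log E_i}\to\infty\quad(i<m).\tag{4}$$
Each time, $U$ is chosen last. We take it so large that Lemma 4 applies to every $r_i$ and $\sigma$, that $r_m\to\infty$, and that $\log c_{K'}=o(U)$.

From now on $O$, $o$ and $\gg$ refer to this sequence of choices, in which $m$ is fixed. We have
$$E_ir_i=o(U),\qquad E_ir_i\log\varpi_i\sim U,\qquad r_i\log H_i\sim U/\mu.\tag{5}$$

The ring $\mathcal R=\bigotimes_i\mathcal O_i[w_i,Y_i]$, with tensor product over $\overline{\mathbb Q}$, is a domain. It is free of bounded rank over the polynomial ring $\overline{\mathbb Q}[w,x,Y]$ in all the blocks $w_i,x_i,Y_i$. A basis is given by monomials in the $y_i$.

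A *plain product* is a product of one plain term from each factor. A *$\sigma$-product* is a product of one $\sigma$-term from each factor, of total weight at least $m(2\tau-3\epsilon)$. Let $\mathcal W=\bigotimes\mathcal V_i$ and $\mathcal F_\sigma$ be their respective spans.

The $\sigma$-terms of factor $i$ lie in $S_{r_i}[w_i,Y_i]$. They have degree $O(E_ir_i)$ in $w_i$ and $O(r_i)$ in $Y_i$. Hence $\dim\mathcal F_\sigma=O(\dim\mathcal W)$. Also $\dim\mathcal W\le U^{O(1)}$.

Consider the tensor product of the bases of Lemma 4. By Chebyshev's inequality, the proportion of its elements with total weight less than $m(2\tau-3\epsilon)$ is at most $1/(m\epsilon^2)$. By (3),
$$\dim\Big(\mathcal W\cap\bigcap_\sigma\mathcal F_\sigma\Big)\ge\tfrac12\dim\mathcal W.\tag{6}$$

Multiplication by $g_{ij}$ on $\mathcal O_i$ is given by a matrix of small polynomials in $x_i$. By (5), multiplication on $\mathcal R$ by a plain product or a $\sigma$-product is therefore given by a matrix over $\mathcal O_{K'}[w,x,Y]$ whose entries satisfy
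$$\deg_{w_i}=O(E_ir_i),\qquad\deg_{x_i},\ \deg_{Y_i}=O(r_i),\qquad\|\cdot\|\le e^{o(U)}.\tag{7}$$

Choose a basis of $\mathcal W$ consisting of plain products, and a basis of each $\mathcal F_\sigma$ consisting of $\sigma$-products. Require a combination of the first basis to equal, for every $\sigma$, a combination of the basis of $\mathcal F_\sigma$.

This is a linear system in $O(\dim\mathcal W)$ unknowns. By (7), its coefficients lie in $\mathcal O_{K'}$ and have size at most $e^{o(U)}$. By (6), its solution space has dimension at least $\frac12\dim\mathcal W$. So the exponent in Siegel's lemma is bounded.

We obtain a nonzero $P\in\mathcal R$ that is a combination of plain products and also, for each $\sigma$, a combination of $\sigma$-products. Each combination has at most $e^{o(U)}$ terms, with coefficients in $\mathcal O_{K'}$ of size at most $e^{o(U)}$.

### 2.5. The index of $P$

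For $F\in\mathcal R$, let $\widehat F$ be the power series obtained by substituting
$$w_i=\varpi_i^{-1}+u_i,\qquad Y_{il}=(1+v_{il})\,\mathsf e_{il}(-u_i),\qquad x_i=\bar x_i+\Delta_iz_i,\qquad y_i=\varphi_i(z_i).$$
Give weight $1/(E_ir_i)$ to $u_i$, and weight $1/r_i$ to the components of $v_i$ and $z_i$. Let $\operatorname{ind}F\ge 0$ be the least weight of a monomial of $\widehat F$. This is a valuation, and $\operatorname{ind}Y_{il}=0$.

**Lemma 5.** $\operatorname{ind}P\gg1$.

*Proof.* Put
$$\Psi=\widehat P\cdot\prod_i\chi_i^{r_i}\varpi_i^{\lfloor\tau E_ir_i\rfloor}.$$
By Lemma 3(b) and the expression of $P$ in plain products, $\Psi$ has coefficients in $\mathcal O_{K'}$.

Let $\psi$ be a complex embedding of $K'$, and put $\sigma=\psi|_K$. We apply $\psi$ to all coefficients and estimate on the polydisc
$$|u_i|\le1/\varpi_i,\qquad|v_i|\le H_i^{-\mu},\qquad|z_i|\le H_i^{-C_0}.$$

Drop the index $i$ and put $\zeta=\psi(\varpi)u$, so that $|\zeta|\le1$. Up to errors of at most $e^{O(E)}E^{-E}$, the quantities $\mathsf e_l(w)$ and $Y_l$ become $e^{(1+\zeta)\sigma\gamma_l}$ and $e^{-\zeta\sigma\gamma_l}$. Their product is $e^{\sigma\gamma_l}$ up to an error of the same form. By (1), (2) and Lemma 3(b),
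$$|\chi\lambda_\sigma|\le He^{O(E)}E^{-E},\qquad|\chi g_j|\le2H,\qquad|w|\le2/\varpi,\qquad|Y_l|=O(1).$$
By (5), a $\sigma$-term of weight $\nu$, multiplied by $\chi^r$, is thus bounded by $\exp\big(U(1/\mu-\nu+o(1))\big)$.

The expression of $P$ in $\sigma$-products, together with (3), now gives eventually
$$|\Psi^\psi|\le\exp\Big(mU\big(\tau+1/\mu-(2\tau-3\epsilon)+o(1)\big)\Big)\le e^{-m\epsilon U}.$$
By Cauchy's inequalities and (5), the coefficient of a monomial of weight $\theta$ in $\Psi^\psi$ has absolute value at most $\exp(-m\epsilon U+O(\theta U))$.

If $\theta$ is below a fixed positive constant, this is less than $1$ for every $\psi$. The corresponding coefficient of $\Psi$ is an algebraic integer, so it vanishes. ∎

### 2.6. Eliminating the variables $Y$

Consider a nonzero polynomial $F(w,x,Y)$ with algebraic integer coefficients, depending on our choices. Call it *singular* if there is an integer $L\ge1$, also depending on the choices, such that
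$$\deg_{w_i}F=O(LE_ir_i),\quad\deg_{x_i}F,\ \deg_{Y_i}F=O(Lr_i),\quad\log\|F\|=o(LU),\quad\operatorname{ind}F\gg L .$$

The determinant of multiplication by $P$ on $\mathcal R$ is nonzero because $\mathcal R$ is a domain. By the Cayley–Hamilton theorem it is divisible by $P$ in $\mathcal R$. By (7) and Lemma 5 it is singular, with $L=1$.

**Lemma 6.** *Let $F$ be singular, and let $Z$ be one of the variables $Y_{il}$. Then there is a singular polynomial that involves neither $Z$ nor any $Y$-variable absent from $F$.*

*Proof.* All operations take place in block $i$, and we drop this index. Write $F=\sum_{k\in\mathcal K}F_k$, where $F_k\ne0$ is the part of degree $k$ in $Z$. Put $s=|\mathcal K|=O(Lr)$. For parameters $\eta_{la}$, define
$$\mathsf f_l(\zeta)=\mathsf e_l(-\zeta)+\sum_{E<a<s}\eta_{la}\zeta^a,\qquad F(w+\zeta,Y\mathsf f(\zeta))=\sum_a(\partial_aF)\,\zeta^a,$$
and
$$W=\det(\partial_aF_k)_{0\le a<s,\ k\in\mathcal K}.$$
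Then $W$ is a power of $Z$ times a polynomial $W'$ free of $Z$. No new $Y$-variable occurs in $W'$. We show that $W'$ is singular, with $sL$ in place of $L$, for suitable $\eta_{la}$.

*Nonvanishing.* First take $\eta_{la}=(-\gamma_l\varpi)^a/a!$. Then $\partial_a=\mathcal D^a/a!$ for $a<s$, where
$$\mathcal D=\frac\partial{\partial w}-\varpi\sum_l\gamma_lY_l\frac\partial{\partial Y_l}.$$
Fix a monomial order. Let $\mathfrak m_k$ be the leading term of $F_k$, and let $I(k)$ be its exponent in $Y$. Then
$$\mathcal D^aF_k=\omega_k^a\,\mathfrak m_k+\text{lower terms},\qquad\omega_k=-\varpi\sum_lI(k)_l\gamma_l.$$
The $\omega_k$ are distinct, because the $I(k)$ are distinct and the $\gamma_l$ are linearly independent over $\mathbb Q$. Vandermonde's formula gives $W\ne0$.

So $W$ is nonzero as a polynomial in the $\eta_{la}$. We can therefore choose the $\eta_{la}$ to be *roots of unity* with $W\neq0$, and we do so.

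*Size.* Now $W$ has algebraic integer coefficients, and its degrees are at most $s$ times those of $F$. In every embedding, the majorant series of $\mathsf f_l$ at $\zeta=1/2$ is at most $e^{O(E)}$. Thus, for $a<s$,
$$\|\partial_aF_k\|\le2^s\,\|F\|\,e^{O(LEr)}\le e^{o(LU)}.$$
It follows that $\log\|W\|=o(sLU)$.

*Index.* The substitution of §2.5 turns $F(w+\zeta,Y\mathsf f(\zeta))$ into $\widehat F(u+\zeta,v')$, where
$$1+v'_l=(1+v_l)\frac{\mathsf e_l(-u)\,\mathsf f_l(\zeta)}{\mathsf e_l(-u-\zeta)}\equiv1+v_l\pmod{(u,\zeta)^{E+1}}.$$
Give $\zeta$ the weight $1/(Er)$. Then every monomial of $v_l'$ has weight at least $1/r$. Hence
$$\operatorname{ind}\partial_aF\ge\operatorname{ind}F-\frac a{Er}.$$

The operator $\vartheta=Z\,\partial/\partial Z$ becomes $(1+v_l)\,\partial/\partial v_l$ for the relevant $l$. So it lowers the index by at most $1/r$.

Since $\vartheta^j\partial_aF=\sum_kk^j\partial_aF_k$, the determinant $\det(\vartheta^j\partial_aF)_{0\le a,j<s}$ is a nonzero constant times $W$. Therefore
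$$\operatorname{ind}W'=\operatorname{ind}W\ge\sum_{j=0}^{s-1}\max\Big(0,\ \operatorname{ind}F-\frac s{Er}-\frac jr\Big).$$
We have $\operatorname{ind}F\ge\theta L$ for a fixed $\theta>0$, and $s/(Er)=o(L)$. Each term with $j\le\theta Lr/2$ is thus eventually at least $\theta L/3$. There are at least $\min(s,\theta Lr/2)\gg s$ such terms. So $\operatorname{ind}W'\gg sL$. ∎

### 2.7. End of the proof

Applying Lemma 6 a total of $m\rho$ times gives a singular polynomial $F(w,x)$. Order its blocks of variables as $w_1,x_1,\dots,w_m,x_m$. Bound their degrees by
$$d_{2i-1}=C_1LE_ir_i,\qquad d_{2i}=C_1Lr_i,$$
with a fixed integer $C_1$.

By (4), all ratios of consecutive $d_j$ tend to infinity. With the weights $1/d_j$, the order of $F$ at $(\varpi_1^{-1},\bar x_1,\dots,\varpi_m^{-1},\bar x_m)$ is at least a fixed positive number. Finally, $h(F)+d_1=o(LU)$.

The product theorem and (5) give an index $i$ and a nonzero polynomial $A$ of bounded degree for which one of the following holds.

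* $A(\varpi_i^{-1})=0$ and $h(A)=o(\log\varpi_i)$. This contradicts $\log\varpi_i=h(\varpi_i^{-1})\le h(A)+\log2$.
* $A(\bar x_i)=0$ and $h(A)=o(\log H_i)$. This contradicts Lemma 3(c).

Theorem 1 is proved. ∎

## 3. Proof of Theorem 2

### 3.1. Notation and parameters

Let $\sigma$ run over the $d$ embeddings of $K$ into $\mathbb C$. We shall bound from below the absolute value of
$$\mathcal N=\prod_\sigma\sum_jb_je^{\sigma\beta_j}.$$

Let $\Gamma$ be the additive group generated by the $\sigma\beta_j$. Its group algebra $\mathbb C[\Gamma]$, with basis $(Y^\gamma)_{\gamma\in\Gamma}$, is a domain. On $\mathbb C[\Gamma][X_1,\dots,X_N]$, let $B$ be the derivation with $BY^\gamma=\gamma Y^\gamma$ and $BX_j=0$. Then $e^{zB}$ is a ring automorphism for each $z\in\mathbb C$. Let $\operatorname{ev}$ be the homomorphism $X\mapsto b$, $Y^\gamma\mapsto1$. Put
$$G=\prod_\sigma\sum_jX_jY^{\sigma\beta_j},\qquad\text{so that}\qquad\operatorname{ev}(e^BG)=\mathcal N .$$

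Since $\beta_1=0$, the form $G$ is monic of degree $d$ in $X_1$. It is invariant under the Galois action on the exponents $\gamma$. Let $\mathcal B\ni0$ be its set of exponents, and let $k\mathcal B$ denote the $k$-fold sumset.

Put
$$\Theta=\frac{12d^2N^2}\varepsilon,\quad\lambda=6+\Big\lceil\frac{7dN}\varepsilon\Big\rceil,\quad\kappa=N\lambda,\quad r=d(\kappa+N),\quad s=\binom{r+N-1}{N-1}.$$
Then $\Theta\ge48$, $\kappa<r\le\Theta-1$ and $s\le\Theta^{N-1}$.

The sets $\Phi_j=(j\kappa)\mathcal B$ increase with $j$. For $j\le\Theta^{N+2}$ they satisfy
$$|\Phi_j|\le(j\kappa+1)^{d(N-1)}\le\Theta^{d(N-1)(N+3)}<e^{\Theta^2-1}.$$
So $|\Phi_{j-1}|\ge(1-\Theta^{-N})|\Phi_j|$ for some $j$ with $1\le j\le\Theta^{N+2}$. Put $\Phi=\Phi_j$ and $\Phi'=\Phi_{j-1}$. Then
$$\Phi=\Phi'+\kappa\mathcal B,\qquad s\kappa\,(|\Phi|-|\Phi'|)\le|\Phi|.\tag{8}$$

Let $V$ be the span of the $X^JY^\gamma$ with $X^J$ of degree $r$ and $\gamma\in\Phi$. Its dimension $R=s|\Phi|$ satisfies
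$$R\kappa^2\le\Omega_0:=\Theta^{2dN^2}.$$
All elements of $\Phi+r\mathcal B$ have absolute value at most $A:=\Theta^{N+4}c$.

Put $T_0=\lceil(\Theta^{N+6}cq)^{\Omega_0}\rceil$. Every integer $T\ge T_0$ satisfies
$$T\ge R,\qquad R\kappa T(\kappa+1)N^{dr}e^{5A}\le2^{\kappa T},\qquad T!>(8\kappa qA)^{R\kappa^2T}.\tag{9}$$
The last inequality follows from $T!>(T/e)^T$.

Fix such a $T$. Let $F^k$ be the subspace of elements of $V$ divisible by $G^k$. For $Q\in V[z]$, write $e^{-zB}Q(z)=\sum_av_az^a$ with $v_a\in V$. Define
$$\mathcal M=\{Q\in V[z]:\ v_a\in F^{\kappa-\lfloor a/T\rfloor}\text{ for all }a<\kappa T\}.$$
This is a $\mathbb C[z]$-module containing $z^{\kappa T}V[z]$. It is stable under $\nabla=z(d/dz-B)$, since $\nabla$ multiplies $v_a$ by $a$.

### 3.2. A zero estimate

**Lemma 7.** *Let $W\subset V$ be a $B$-stable subspace, and let $\bar F^k$ be the image of $F^k$ in $\bar V=V/W$. Then*
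$$\sum_{k=1}^\kappa\dim\bar F^k\ge\lambda\dim\bar V-|\Phi|.$$

*Proof.* For any embeddings $\sigma_1,\dots,\sigma_N$, the determinant $\det(e^{z_i\sigma_i\beta_j})_{i,j}$ is a nonzero function of $(z_1,\dots,z_N)$, because its $N!$ terms are distinct exponentials. Choose the $z_i$ so that none of these determinants vanishes, and put $G_i=e^{z_iB}G$.

After the specialization $Y^\gamma\mapsto1$, the $G_i$ become $N$ forms of degree $d$ with no common nontrivial zero. By Macaulay's theorem, the ideal they generate contains all forms of degree greater than $N(d-1)$. Applying this $\kappa$ times, we find $s$ products
$$G_1^{k_1}\cdots G_N^{k_N}X^J,\qquad k_1+\dots+k_N=\kappa,$$
that specialize to a basis of the forms of degree $r$. These products are therefore linearly independent over $\mathbb C[\Gamma]$.

Multiplying them by the $Y^\gamma$ with $\gamma\in\Phi'$ gives $s|\Phi'|$ linearly independent elements of $V$. Among these we can select at least $\dim\bar V-s(|\Phi|-|\Phi'|)$ whose images in $\bar V$ are independent.

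Each selected element lies in at least $\kappa$ of the spaces $e^{z_iB}F^k$, where $1\le i\le N$ and $1\le k\le\kappa$. As $W$ is $B$-stable, the image of $e^{z_iB}F^k$ in $\bar V$ has the same dimension as $\bar F^k$. Hence
$$N\sum_{k=1}^\kappa\dim\bar F^k\ge\kappa\big(\dim\bar V-s(|\Phi|-|\Phi'|)\big).$$
Now use (8). ∎

**Lemma 8.** *There is $Q\in\mathcal M$ with $\deg Q\le(\kappa-\lambda+2)T$ and $\operatorname{ev}Q(1)\ne0$.*

*Proof.* Take a basis $Q_1,\dots,Q_R$ of $\mathcal M$ whose degrees $n_1\le\dots\le n_R$ have minimal sum. Its leading coefficients are linearly independent. Hence $\deg\sum p_iQ_i=\max(\deg p_i+n_i)$ for polynomials $p_i$. Since $\mathcal M\supset z^{\kappa T}V[z]$, the $Q_i(1)$ form a basis of $V$.

Put $n_0=(\kappa-\lambda+1)T$. Some integer $j$ with $n_0<j\le n_0+R+1$ differs from all of $n_1,\dots,n_R$. Let $Q_1,\dots,Q_p$ be the basis elements of degree less than $j$, allowing $p=0$. Their degrees are at most $n_0+T$. Since $\nabla$ raises degrees by at most one, they span a $\nabla$-stable module.

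We claim that $Q_1,\dots,Q_p$ lie in $W[z]$ for a $B$-stable subspace $W$ of dimension $p$. The vector $\eta=Q_1\wedge\dots\wedge Q_p$ satisfies $z(\eta'-B\eta)=a(z)\eta$ for a polynomial $a$. In an eigenbasis of $B$, the ratio of two nonzero coordinates of $\eta$ is a rational function whose logarithmic derivative is a difference of eigenvalues. That difference must vanish, and the ratio is constant. So $\eta$ is a polynomial multiple of a constant eigenvector of $B$. This proves the claim.

Suppose that $\operatorname{ev}Q_i(1)=0$ for all $i\le p$. Then $\operatorname{ev}$ vanishes on $W$. As $b\ne0$, the space $W$ contains none of the $|\Phi|$ eigenspaces of $B$ in $V$. Being $B$-stable, it satisfies $\dim\bar V\ge|\Phi|$, where $\bar V=V/W$.

The images of $Q_{p+1},\dots,Q_R$ form a basis of the image $\bar{\mathcal M}$ of $\mathcal M$ in $\bar V[z]$. Their leading coefficients remain independent, because those of $Q_1,\dots,Q_p$ span $W$. By Lemma 7,
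$$\sum_{i>p}n_i=\dim\big(\bar V[z]/\bar{\mathcal M}\big)=T\sum_{k=1}^\kappa\big(\dim\bar V-\dim\bar F^k\big)\le n_0\dim\bar V .$$
This is impossible, since the sum on the left has $\dim\bar V\ge1$ terms, all greater than $n_0$. ∎

### 3.3. The determinant

**Proposition 9.** *If $T\ge T_0$ and $T!^{\lambda-5}\ge H^r$, then $|\mathcal N|>H^d/T!$.*

*Proof.* Suppose that $|\mathcal N|\le H^d/T!$.

Every $v\in V$ has a unique expansion $v=\sum_{k=0}^\kappa G^k\varrho_k(v)$, where $\varrho_k(v)$ is homogeneous of degree $r-dk$ in $X$, and $\deg_{X_1}\varrho_k(v)<d$ for $k<\kappa$. For a monomial $v$, it is obtained by at most $r$ rounds of the substitution $X_1^d=G-(G-X_1^d)$. In that case the $\varrho_k(v)$ have exponents in $\Phi+r\mathcal B$, and integer coefficients whose absolute values sum to at most $N^{dr}$.

Put $n=(\kappa-\lambda+3)T\le\kappa T$. We consider linear forms on the space of $Q\in V[z]$ of degree less than $n$. We write them as rows in the basis $z^hX^JY^\gamma/h!$, $0\le h<n$. For such a basis element,
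$$v_a=\frac1{a!}\binom ah(-\gamma)^{a-h}X^JY^\gamma.\tag{10}$$
There are two kinds of rows.

* The *equation rows* are the coefficients of $q^aa!\,\varrho_k(v_a)$ for $a<(\kappa-k)T$. Their common kernel consists of the elements of $\mathcal M$ of degree less than $n$. Their entries are algebraic integers of absolute value at most $N^{dr}(2qA)^{\kappa T}$.
* The *jet rows* are
$$Q\longmapsto q^Tn!\,\frac{d^i}{du^i}\operatorname{ev}\big(e^{-uB}Q(1+u)\big)\Big|_{u=0},\qquad0\le i<T.$$
Their entries are algebraic integers, by Leibniz's rule.

Let $Q$ be as in Lemma 8. On the elements $(z-1)^aQ\in\mathcal M$, $0\le a<T$, the jet rows give an invertible triangular matrix. So a maximal independent set of equation rows, together with the $T$ jet rows, is independent. Let $\Delta\ne0$ be a maximal minor of the resulting matrix. It is an algebraic integer.

By the Galois invariance of $G$ and $\Phi$, every conjugate of $\Delta$ is, up to sign, a minor of the same kind. It therefore suffices to show that every such minor has absolute value less than $1$.

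We have
$$\operatorname{ev}\big(e^{-uB}Q(1+u)\big)=\sum_{k=0}^\kappa\mathcal N^k\sum_{a\ge0}(1+u)^a\operatorname{ev}\big(e^B\varrho_k(v_a)\big).$$
The terms with $a<(\kappa-k)T$ are combinations of equation rows. We delete them from the jet rows, which does not change $\Delta$.

For a basis element and $|u|\le1$, formula (10) bounds the remaining sum by
$$\sum_{k=0}^\kappa\Big(\frac{H^d}{T!}\Big)^kN^{dr}e^AH^{r-dk}\sum_{a\ge(\kappa-k)T}\frac{(4A)^a}{a!}\ \le\ (\kappa+1)N^{dr}e^{5A}(4A)^{\kappa T}\frac{H^r}{T!^{\kappa}}.$$
Apply Cauchy's inequality, together with $i!\le T!$ and $n!\le\kappa^{\kappa T}T!^{\kappa-\lambda+3}$. The entries of the modified jet rows then have absolute value at most
$$(\kappa+1)N^{dr}e^{5A}(4\kappa qA)^{\kappa T}\,H^r\,T!^{4-\lambda}.$$
By hypothesis, $H^rT!^{4-\lambda}\le1/T!$.

The minor has order at most $R\kappa T$. By (9), each equation row has $\ell^1$-norm at most $(8\kappa qA)^{\kappa T}$, and each modified jet row has $\ell^1$-norm at most $(8\kappa qA)^{\kappa T}/T!$. Hence, again by (9),
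$$|\Delta|\le(8\kappa qA)^{R\kappa^2T^2}\,T!^{-T}<1 .$$
This is the desired contradiction. ∎

### 3.4. End of the proof

Let $T\ge T_0$ be minimal with $T!^{\lambda-5}\ge H^r$. If $T>T_0$, then $T^{\lambda-5}\le T!$ gives
$$T!^{\lambda-6}\le(T-1)!^{\lambda-5}<H^r .$$
Moreover
$$\frac r{\lambda-6}=dN\Big(1+\frac7{\lambda-6}\Big)\le dN+\varepsilon.$$
So in all cases $T!\le T_0!\,H^{dN+\varepsilon}$. Proposition 9 yields
$$|\mathcal N|\ge H^{d-dN-\varepsilon}/T_0!.$$

Each of the $d$ factors of $\mathcal N$ has absolute value at most $Ne^cH$, and
$$T_0!\,(Ne^c)^d\le\exp(T_0^2)\le\exp\big((2cq)^{\Theta^2\Omega_0}\big)\le\exp\big((2cq)^\Omega\big).$$
Bounding $d-1$ factors from above gives the first assertion of Theorem 2.

If $K\not\subset\mathbb R$, two factors of $\mathcal N$ have absolute value $|\sum_jb_je^{\beta_j}|$. Bounding the other $d-2$ factors from above and taking square roots gives the second assertion. ∎
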